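\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage[onehalfspacing]{setspace}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Ascending auctions without complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ascending auctions with item prices are efficient under gross substitutes, and may lose almost all welfare under general valuations. We show that the absence of complementarities is enough to secure a constant fraction of the optimal welfare. With one ascending path of anonymous item prices, polynomially many rounds, and a final lottery, the auctioneer achieves approximation ratio $2e/(e-1)+\varepsilon\approx 3.16+\varepsilon$ for subadditive bidders and $2+\varepsilon$ for fractionally subadditive bidders. For submodular bidders, a constant ratio is attainable without any randomization, while no ascending item-price auction comes arbitrarily close to full efficiency.
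\end{abstract}

\section{Introduction}

\begin{quotation}
\textit{We must look at the price system as such a mechanism for communicating information if we want to understand its real function [...]. (Hayek, 1945)}
\end{quotation}

\bigskip

In the simplest ascending auction for many items, each item has one price, the bidders say what they would buy at the current prices, and prices never fall. Kelso and Crawford (1982) and Gul and Stacchetti (2000) showed that ascending prices lead to an efficient allocation when the items are gross substitutes. Blumrosen and Nisan (2010) showed that, with general valuations, every ascending item-price auction can be forced to obtain a vanishing fraction of the optimal welfare, however long it runs and however it uses the bids. Their argument relies on complementarities. This left open the standard domains that lie between the two results: submodular, fractionally subadditive (XOS), and subadditive valuations. In these domains, constant approximations are known when the auctioneer can ask for demands at arbitrary prices. Do they survive when prices can only rise?

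We prove that they do. There is an ascending auction with anonymous item prices and polynomially many rounds whose approximation ratio is $2e/(e-1)+\varepsilon$ for subadditive bidders (Theorem \ref{thm:sa}) and, with a different allocation rule, $2+\varepsilon$ for XOS bidders (Theorem \ref{thm:xos}). The prices evolve deterministically and the items are assigned by a lottery. For submodular bidders we also give a fully deterministic auction with a constant ratio (Theorem \ref{thm:det}), and we show that a constant loss cannot be avoided (Theorem \ref{thm:lb}). To our knowledge, no constant ratio was known in this model even for submodular bidders.

An example shows the difficulty. Two bidders want one item each, value each of $m$ items at $1$, and break ties in the same way. An auctioneer who raises the price of every overdemanded item chases them from item to item, until all prices are close to $1$. The prices then add up to almost $m$, although the two bidders can only generate a welfare of $2$. Other bidders, who would have turned to these items later and put them to good use, may never bid on them. A price that has been raised too much cannot be corrected, and whatever it hides stays hidden.

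Our auction is designed so that every price increase, even a mistaken one, produces evidence that the bidders have value. Time runs from $0$ to $1$, and at date $t$ the auctioneer pretends to own $1/t$ copies of each item. She raises prices in a given direction only as long as demand in that direction exceeds this fictitious supply. Let $P$ be the sum of the prices and $U$ the sum of the bidders' indirect utilities. Up to small errors, each unit added to $P$ at date $t$ takes at least $1/t$ units away from $U$. Integration by parts then shows that the \emph{time average} of $U$ is at least the final value of $U+P$, which is an upper bound on the optimal welfare.

It remains to turn this average into an allocation. Each bidder draws a random date and claims a bundle that he demanded at that date, and later claims have priority. An early claim may lose many of its items. However, the value of the lost items is at most their price at a later date plus the bidder's utility at that date. By subadditivity, the items he keeps are therefore worth at least the \emph{decline} of his utility between the two dates, up to some price terms. When supply shrinks as $1/t$, these price terms have a nonnegative sum on every item.

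Like Blumrosen and Nisan (2010), we study the information that prices can elicit. Thus, we assume sincere bidding and make no claim about incentives. We also do not claim that our constants are optimal.

\bigskip

Section 2 sets up the model. Section 3 constructs the price path, and Section 4 converts the bids into allocations. Section 5 contains the two results on submodular bidders. Section 6 discusses earlier work and the questions that remain. The formal proofs are in the Appendix.

\section{Framework}

There are $n\geq 2$ bidders and a set $M$ of $m$ items. Bidder $i$ has a valuation $v_i:2^M\rightarrow\mathbb{R}_+$, which is monotone and satisfies $v_i(\emptyset)=0$. For $p\in\mathbb{R}_+^M$, write $p(S)=\sum_{j\in S}p_j$ and $|p|=p(M)$. A valuation $v$ is
\begin{itemize}
\item \emph{subadditive} if $v(S\cup T)\leq v(S)+v(T)$ for all $S,T$;
\item \emph{XOS} if for every $D$ there is $a\in\mathbb{R}_+^M$ such that $a(D)=v(D)$ and $a(S)\leq v(S)$ for all $S$;
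\item \emph{submodular} if $v(S\cup T)+v(S\cap T)\leq v(S)+v(T)$ for all $S,T$.
\end{itemize}
Each class contains the next, and the last contains the gross substitutes valuations (Lehmann et al., 2006).

An allocation is a profile $(S_i)_i$ of disjoint bundles, and its welfare is $\sum_i v_i(S_i)$. Let $\OPT$ be the maximum welfare. We fix the unit of account by assuming $\OPT\geq 1$, as is the case when values are integers and not all zero. The auctioneer need not know any upper bound on $\OPT$.

At prices $p$, bidder $i$ has indirect utility $u_i(p)=\max_S\{v_i(S)-p(S)\}$, and he \emph{demands} the bundles that attain the maximum. Let $U(p)=\sum_i u_i(p)$. We will often use that
\begin{equation}
v_i(S)\leq u_i(p)+p(S)\ \text{ for all }S,p,\qquad\text{and hence}\qquad \OPT\leq U(p)+|p|. \label{eq:dual}
\end{equation}

\begin{definition}
An \textbf{ascending auction} starts at zero prices. In each round, the auctioneer announces one price vector, coordinatewise at least as high as the previous one, and every bidder names one bundle that he demands. The prices, the stopping time, and the final allocation or lottery over allocations depend only on the bundles named so far.
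\end{definition}

Bidders may break ties arbitrarily, and they are never asked anything else. An auction has \emph{ratio} $c$ on a class of valuations if its expected welfare is at least $\OPT/c$ at every profile from the class. It is \emph{polynomial} if its number of rounds is polynomial in $n$, $m$, $\log(2+\OPT)$, and, where relevant, $1/\varepsilon$.

\section{Prices under a shrinking supply}

\subsection{Clearing a fictitious supply}

We first describe a procedure that brings the average demand for every item down to a given level $s>0$, and makes sure that each unit of price increase costs the bidders about $s$ units of utility or more. Fix $\gamma\in(0,1/10]$ and $\theta\in(0,1]$, and let
\[
\lambda=\frac{s}{(1+\gamma)^2},\qquad N=\left\lceil\frac{n\ln(2m)}{\gamma^2\lambda}\right\rceil,\qquad \eta=\frac{\gamma\theta}{N}.
\]
In any round, let $d_j$ denote the number of bidders whose bundle contains $j$.

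\paragraph{Pushes}
Let $p$ be the current prices and let $z\in\mathbb{R}_+^M$ satisfy $|z|=1$. A \textbf{push} in direction $z$ announces the prices $p+\eta(1+\gamma)^h z$ for $h=0,1,2,\ldots$, and stops at the first round in which $z\cdot d<\lambda$. The bundles named in that round form the \emph{closing profile} of the push.

\paragraph{Sweeps}
A \textbf{sweep} consists of $N$ consecutive pushes, whose directions follow the multiplicative weights rule (see Arora et al., 2012). At the start of the sweep, every item has weight $w_j=1$. Each push has direction $w/|w|$. After the push, each $w_j$ is multiplied by $1+\gamma d_j/n$, where $d$ refers to the closing profile. A sweep that starts at prices $q$ is \emph{quiet} if it raises the sum of the prices by at most $\theta(1+|q|)$.

\begin{definition}
To \textbf{clear supply} $s$, the auctioneer performs sweeps until one of them is quiet. The \textbf{sample} of bidder $i$ is the list of his $N$ bundles in the closing profiles of this last sweep.
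\end{definition}

\begin{proposition}\label{prop:clear}
Suppose that the auctioneer clears supply $s$ starting from prices $p$. The procedure ends, at some prices $p'$, after a number of rounds polynomial in $n,m,1/s,1/\gamma,1/\theta$ and $\log(2+\OPT)$. Moreover:
\begin{enumerate}
\item[(a)] every bundle $D$ in the sample of $i$ satisfies
\[
v_i(D)-p'(D)\geq u_i(p')-\theta(1+|p'|);
\]
\item[(b)] if every bidder draws a bundle uniformly from his sample, each item belongs to at most $s$ bundles in expectation;
\item[(c)] the auctioneer can compute from the bids numbers $b_i\leq u_i(p)-u_i(p')$ such that
\[
\sum_i b_i\geq s\big((1-4\gamma)|p'-p|-\theta\big).
\]
\end{enumerate}
\end{proposition}

Proposition \ref{prop:clear} holds for arbitrary valuations. It controls demand only on average over a sample, and this is what stops the chase in the example of the introduction. The two bidders collide in every round, but their average demand for each item is small.

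\subsection{The clock}

\begin{definition}
Let $1/\gamma\geq 10$ be an integer, and set $K=n/\gamma$ and $\theta=\gamma/K$. The \textbf{shrinking-supply clock} opens with one round at zero prices and then runs through stages $k=1,\ldots,K$. At each stage $k\leq 1/\gamma$, prices stay at zero and the sample of each bidder consists of his opening bid. At each stage $k>1/\gamma$, the auctioneer clears supply $K/k$.
\end{definition}

We associate each \emph{date} $t\in(0,1]$ with stage $\lceil Kt\rceil$. Let $p^t$ be the prices at the end of that stage, and write $u_i^t=u_i(p^t)$ and $U^t=U(p^t)$. Let $D_i^t$ be a uniform draw from the sample of $i$ at that stage, and define
\[
\ell_{ij}(t)=\Pr(j\in D_i^t),\qquad L_{ij}(t)=\int_t^1\ell_{ij}(t')\,dt',\qquad \ell_j=\sum_i\ell_{ij},\qquad L_j=\sum_i L_{ij}.
\]
The auctioneer knows these functions. Finally, let
\[
\Phi=U^1+|p^1|,\qquad \delta=\theta(1+|p^1|).
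\]
By (\ref{eq:dual}), we have $\Phi\geq\OPT$.

\begin{proposition}\label{prop:clock}
The shrinking-supply clock has the following properties:
\begin{enumerate}
\item[(i)] $v_i(D_i^t)-p^t(D_i^t)\geq u_i^t-\delta$ for all $i$, $t$ and all draws, and $n\delta\leq\gamma\Phi$;
\item[(ii)] $\ell_j(t)\leq 1/t$ for all $j$ and $t$;
\item[(iii)] $\int_0^1U^t\,dt\geq(1-6\gamma)\Phi$.
\end{enumerate}
\end{proposition}

\section{From bids to allocations}

Both allocation rules of this section start in the same way. Independently for each bidder $i$, the auctioneer draws a date $t_i$ uniformly from $(0,1]$ and a bundle $D_i=D_i^{t_i}$. We say that $i$ \emph{claims} the items in $D_i$ at date $t_i$. Thus, $L_j(t)$ is the expected number of claims on item $j$ dated after $t$.

\subsection{Subadditive bidders}

Give each item a \emph{cutoff date}
\[
c_j=\min\{t\in[0,1]:L_j(t)\leq 1\},
\]
and cancel the claims that are not dated after it. Bidder $i$ is left with the random bundle $T_i=\{j\in D_i:t_i>c_j\}$. These bundles are feasible in expectation, and they retain most of the value.

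\begin{proposition}\label{prop:frac}
For every item $j$, $\sum_i\Pr(j\in T_i)\leq 1$. If the valuations are subadditive, then
\[
\sum_i\E\,v_i(T_i)\geq\Big(1-\frac1e-5\gamma\Big)\Phi.
\]
\end{proposition}

The proof compares a claim dated $t$ with the prices at date $et$. By property (ii), the interval between these two dates carries at most one claim on each item in expectation. This is just what is needed for the price terms to have a nonnegative sum. What remains is the average decline of utility between $t$ and $et$, counting utility as zero after date $1$, and this equals $(1-1/e)\int_0^1U^t\,dt$.

To obtain an allocation, we use the following result.

\medskip
\noindent\textbf{Oblivious rounding (Feige, 2009).} \textit{Let $T_1,\ldots,T_n$ be random bundles with $\sum_i\Pr(j\in T_i)\leq 1$ for every item $j$. There is a lottery over allocations, which depends only on the distributions of the $T_i$, whose expected welfare is at least $\frac12\sum_i\E\,v_i(T_i)$ at every profile of monotone subadditive valuations.}
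\medskip

The lottery requires no further information from the bidders. Applying it to the bundles of Proposition \ref{prop:frac}, with $\gamma$ a sufficiently small multiple of $\varepsilon$, gives our main result.

\begin{theorem}\label{thm:sa}
For every $\varepsilon\in(0,1)$, there is a polynomial ascending auction with ratio $\frac{2e}{e-1}+\varepsilon$ for subadditive bidders.
\end{theorem}

\subsection{XOS bidders}

For XOS bidders, it is better to resolve the conflicts directly. Let the claim of $i$ on each item $j\in D_i$ \emph{survive}, independently, with probability $\exp(-L_{ij}(t_i))$. Give each item to the bidder with the latest surviving claim on it, if there is one. Under this rule, a claim on $j$ dated $t$ succeeds with probability exactly $\exp(-L_j(t))$, whoever makes it.

\begin{theorem}\label{thm:xos}
For XOS bidders, this rule yields expected welfare at least $(\frac12-5\gamma)\Phi$. Hence, for every $\varepsilon\in(0,1)$, there is a polynomial ascending auction with ratio $2+\varepsilon$ for XOS bidders, and in particular for submodular bidders.
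\end{theorem}

The proof follows that of Proposition \ref{prop:frac}, with the comparison date $et$ replaced by $t/\xi$, where $\xi$ is uniform on $(0,1]$.

\begin{remark}
By the first inequality in (\ref{eq:dual}), $\Phi$ also bounds the welfare of any random bundles that are feasible in expectation. So Theorems \ref{thm:sa} and \ref{thm:xos} hold with the value of the configuration linear program in place of $\OPT$.
\end{remark}

\section{Submodular bidders}

\subsection{Dispensing with the lottery}

The lottery protects the auctioneer against a specific kind of ignorance. When the clock stops, a bidder may still enjoy a large surplus, and the bids do not say which items of his bundle generate it. With submodular bidders, the auctioneer can do without this protection.

\begin{theorem}\label{thm:det}
There is a deterministic polynomial ascending auction with ratio $100$ for submodular bidders.
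\end{theorem}

We have not tried to optimize the constant. The auctioneer halves the fictitious supply at every stage and continues \emph{below one}, until almost no surplus is left. A bidder may now receive pieces of bundles that he demanded at several stages, and submodularity allows us to add up their contributions. This gives a lower bound on welfare that the auctioneer can evaluate from the bids alone. The bound is large for a random selection of pieces, so she can pick a selection for which it is large.

\subsection{Full efficiency is out of reach}

The next result holds in a more permissive model. The auctioneer may use a separate ascending path of item prices for each bidder, ask for all the demanded bundles, randomize, and take any number of rounds.

\begin{theorem}\label{thm:lb}
With two submodular bidders and four items, no ascending item-price auction has ratio below $106/105$.
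\end{theorem}

In the proof, efficiency depends on which of two disjoint pairs of items the first bidder values more. Prices that make him demand one pair are so high on the other pair that he will never demand it afterwards.

\section{Comparison with the literature}

\subsection{Ascending versus unrestricted demand queries}

With unrestricted prices, polynomially many demand queries solve the configuration linear program (Blumrosen and Nisan, 2009). Feige's (2009) rounding procedures then give ratio $2$ for subadditive bidders and $e/(e-1)$ for XOS bidders. For large numbers of bidders, neither ratio can be improved by a constant with polynomial communication (Dobzinski et al., 2010). For submodular bidders, Feige and Vondr\'{a}k (2010) do better than $e/(e-1)$. These algorithms move prices up and down freely.

Proposition \ref{prop:frac} says that a single ascending path recovers almost a $1-1/e$ fraction of the value of the linear program. The best ratio of a polynomial ascending auction therefore lies between $2$ and $2e/(e-1)$ for subadditive bidders, and between $e/(e-1)$ and $2$ for XOS bidders. We leave the exact values open. We also do not know whether a constant ratio is attainable without a lottery in these two classes.

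\subsection{Comparison with Blumrosen and Nisan (2010)}

We follow Blumrosen and Nisan in defining an ascending auction only by the monotonicity of prices, and in letting the allocation depend on the whole history of bids. They conclude that, for general valuations, efficiency requires prices that are both non-linear and personalized, and that simpler prices can be very inefficient. Our results separate these two conclusions. Item prices already fail to be efficient for submodular bidders, but the unbounded loss is due to complementarities. The method behind Theorem \ref{thm:lb}, which is to exhibit two values that no single ascending path can both reveal, is theirs and that of Gul and Stacchetti (2000). The latter use it to show that an ascending auction cannot compute Vickrey payments under gross substitutes.

\subsection{Other related literature}

The closest positive result is by Fu et al.\ (2012), whose ascending process reaches a conditional equilibrium, and thereby half of the optimal welfare, for submodular bidders. There, a bidder holds a provisional bundle that he cannot give up, and he reports what he would like to \emph{add} to it. This amounts to a demand query in which his own items are free, so the prices he faces are neither anonymous nor monotone. Theorem \ref{thm:xos} obtains the same constant, up to $\varepsilon$, from ordinary demands and on a larger class.

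Krysta and V\"{o}cking (2012) combine increasing posted prices with a lottery and obtain ratio $O(\log m)$ for XOS bidders. Their mechanism is also truthful. Bousquet et al.\ (2016) prove ratio $O(C^2\log n\log^2m)$ for a version of the combinatorial clock auction in which bids contain at most $C$ items. Their result allows complementarities, whereas ours needs no bound on the size of the bundles.

Ben-Zwi et al.\ (2013) find a class of submodular valuations, beyond gross substitutes, for which an ascending auction reaches a Walrasian equilibrium. Ben-Zwi and Newman (2023) show, under a complexity assumption, that no efficient ascending auction finds minimal envy-free prices for all submodular valuations. Our clock does not look for equilibrium prices, and the allocation draws on the entire path.

Several of our tools are standard. The function $U(p)+|p|$ is the Lyapunov function of Ausubel (2006). The sweeps use multiplicative weights in the way that is customary for packing problems (Arora et al., 2012), and the pushes are what makes them compatible with irreversible prices. The rule of Section 4.2 is an item-by-item contention resolution scheme, in the spirit of Feige (2009) and Feige and Vondr\'{a}k (2010).

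\section{Appendix}

\textbf{Proof of Proposition \ref{prop:clear}.} We start with a single push, from prices $q$ in direction $z$. If bidder $i$ names $D_i$ at prices $q+\sigma' z$, then
\begin{equation}
u_i(q)\geq v_i(D_i)-q(D_i)=u_i(q+\sigma' z)+\sigma' z(D_i). \label{eq:push}
\end{equation}
If the push does not stop at this round, then $\sum_i z(D_i)=z\cdot d\geq\lambda$, so $\lambda\sigma'\leq U(q)\leq n\OPT$. Hence the push lasts at most $2+\log_{1+\gamma}(1+n\OPT/(\lambda\eta))$ rounds.

Let $\sigma$ be the total price increase in the push. If the push has at least two rounds, \emph{credit} bidder $i$ with $\sigma' z(D_i)$, where $\sigma'=\sigma/(1+\gamma)$ and $D_i$ is his bid in the penultimate round. Otherwise $\sigma=\eta$, and we credit him with $0$. By (\ref{eq:push}), and since $u_i$ is nonincreasing, his credit is at most the decline of his utility during the push. In both cases, the credits add up to at least $\lambda(\sigma-\eta)/(1+\gamma)$. Since $N\eta=\gamma\theta$, the credits in a sweep with total price increase $\rho$ add up to at least
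\begin{equation}
\frac{s}{(1+\gamma)^3}\,(\rho-\gamma\theta). \label{eq:sweep}
\end{equation}
If the sweep is not quiet, then $\rho>\theta$, and (\ref{eq:sweep}) is at least $s(1-4\gamma)\rho$. If it is quiet, (\ref{eq:sweep}) is at least $s((1-4\gamma)\rho-\theta)$.

Termination. Let $R$ be the cumulative price increase over the non-quiet sweeps performed so far. The credits add up to at most $U(p)\leq n\OPT$, so $R\leq 2n\OPT/s$. Each non-quiet sweep adds more than $\theta(1+R)$ to $R$. Hence there are at most $\log_{1+\theta}(1+2n\OPT/s)$ of them, and the bound on the number of rounds follows.

Part (c). Let $b_i$ be the sum of the credits of $i$, and note that exactly one sweep is quiet.

Part (a). A bundle $D$ in the sample of $i$ was demanded at some prices $q\leq p'$ during the quiet sweep, so $|p'-q|\leq\theta(1+|p'|)$. Then
\[
v_i(D)-p'(D)\geq u_i(q)-|p'-q|\geq u_i(p')-\theta(1+|p'|).
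\]

Part (b). Let $\bar d_j$ be the average of $d_j$ over the closing profiles of the last sweep. Each update multiplies $|w|$ by $1+\gamma\, z\cdot d/n\leq\exp(\gamma\lambda/n)$. Since $(1+\gamma)^x\leq 1+\gamma x$ for $x\in[0,1]$, at the end of the sweep
\[
(1+\gamma)^{N\bar d_j/n}\leq w_j\leq|w|\leq m\exp(\gamma\lambda N/n).
\]
Taking logarithms and using $\ln(1+\gamma)\geq\gamma/(1+\gamma)$, we get
\[
\bar d_j\leq(1+\gamma)\Big(\lambda+\frac{n\ln m}{\gamma N}\Big)\leq(1+\gamma)^2\lambda=s.\qquad\blacksquare
\]

\bigskip

\textbf{Proof of Proposition \ref{prop:clock}.} At stages $k\leq 1/\gamma$, the sampled bundles are demanded at the current prices, and each item is in at most $n\leq K/k$ of them. At the other stages, Proposition \ref{prop:clear}(a,b) applies. This gives the first inequality in (i), and it gives (ii) because $K/\lceil Kt\rceil\leq 1/t$. Since $\Phi\geq\max\{1,|p^1|\}$, we also have $n\delta=\gamma^2(1+|p^1|)\leq\gamma\Phi$.

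For (iii), let $q^k=p^{k/K}$. For $k>1/\gamma$, Proposition \ref{prop:clear}(c) yields
\begin{align*}
\frac{k-1}{K}\big(U(q^{k-1})-U(q^k)\big)&\geq\Big(1-\frac1k\Big)\big((1-4\gamma)|q^k-q^{k-1}|-\theta\big)\\
&\geq(1-5\gamma)|q^k-q^{k-1}|-\theta.
\end{align*}
The resulting inequality also holds for $2\leq k\leq 1/\gamma$, where prices do not move. Sum over $k=2,\ldots,K$. The left-hand side becomes $\frac1K\sum_{k=1}^KU(q^k)-U(q^K)=\int_0^1U^t\,dt-U^1$. Since $q^1=0$ and $K\theta=\gamma$,
\[
\int_0^1U^t\,dt\geq U^1+(1-5\gamma)|p^1|-\gamma\geq(1-6\gamma)\Phi.\qquad\blacksquare
\]

\bigskip

The next two proofs use the following facts. First, by Proposition \ref{prop:clock}(ii),
\begin{equation}
L_j(t)-L_j(\tau)\leq\ln(\tau/t)\qquad\text{for }0<t\leq\tau\leq 1. \label{eq:window}
\end{equation}
Second, prices are nondecreasing step functions of the date. So there are numbers $\Delta_{j\tau}\geq 0$ such that
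\begin{equation}
p_j^t=\sum_{\tau<t}\Delta_{j\tau}\qquad\text{for }t\in(0,1]. \label{eq:jumps}
\end{equation}
Here and below, sums over $\tau$ range over $\{1/K,\ldots,(K-1)/K\}$.

\bigskip

\textbf{Proof of Proposition \ref{prop:frac}.} We have $\sum_i\Pr(j\in T_i)=L_j(c_j)\leq 1$. By (\ref{eq:window}), $L_j(1/e)\leq 1$, so $c_j\leq 1/e$. By continuity, $L_j(c_j)=1$ whenever $c_j>0$.

Fix a bidder $i$ and suppose that $t_i=t$. If $t>1/e$, then $T_i=D_i$, and by Proposition \ref{prop:clock}(i),
\[
v_i(T_i)\geq u_i^t-\delta+p^t(D_i).
\]
If $t\leq 1/e$, then subadditivity and (\ref{eq:dual}) at prices $p^{et}$ give
\[
v_i(T_i)\geq v_i(D_i)-v_i(D_i\setminus T_i)\geq u_i^t-\delta+p^t(D_i)-u_i^{et}-p^{et}(D_i\setminus T_i).
\]
Take expectations and sum over $i$. Since $\int_0^{1/e}U^{et}\,dt=\frac1e\int_0^1U^t\,dt$, we obtain
\begin{equation}
\sum_i\E\,v_i(T_i)\geq\Big(1-\frac1e\Big)\int_0^1U^t\,dt-n\delta+\sum_jB_j, \label{eq:sa}
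\end{equation}
where
\[
B_j=\int_0^1\ell_j(t)\,p_j^t\,dt-\int_0^{c_j}\ell_j(t)\,p_j^{et}\,dt.
\]
By (\ref{eq:jumps}),
\[
B_j=\sum_\tau\Delta_{j\tau}L_j(\tau)-\sum_{\tau:\,\tau/e<c_j}\Delta_{j\tau}\big(L_j(\tau/e)-L_j(c_j)\big).
\]
If $\tau/e<c_j$, then $L_j(c_j)=1$, and (\ref{eq:window}) gives $L_j(\tau/e)-1\leq L_j(\tau)$. Hence $B_j\geq 0$. By (\ref{eq:sa}) and Proposition \ref{prop:clock},
\[
\sum_i\E\,v_i(T_i)\geq\Big(1-\frac1e\Big)(1-6\gamma)\Phi-\gamma\Phi\geq\Big(1-\frac1e-5\gamma\Big)\Phi.\qquad\blacksquare
\]

\bigskip

\textbf{Proof of Theorem \ref{thm:xos}.} Let $r_j(t)=\exp(-L_j(t))$. The probability that bidder $i'$ has a surviving claim on $j$ dated after $t$ is
\[
\int_t^1\ell_{i'j}(t')\exp(-L_{i'j}(t'))\,dt'=1-\exp(-L_{i'j}(t)).
\]
Equal dates have probability zero. So, conditional on $t_i=t$ and $D_i=D$, bidder $i$ receives each $j\in D$ with probability $\exp(-L_{ij}(t))\prod_{i'\neq i}\exp(-L_{i'j}(t))=r_j(t)$.

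For dates $t'>1$, set $p_j^{t'}=+\infty$ and $u_i^{t'}=U^{t'}=0$. Let $\xi$ be uniform on $(0,1]$.

Step 1: one bidder. Fix $i$, $t_i=t$ and $D_i=D$. Take $a\in\mathbb{R}_+^M$ with $a(D)=v_i(D)$ and $a(S)\leq v_i(S)$ for all $S$, and let $\hat a_j=\max\{a_j,p_j^t\}$. Proposition \ref{prop:clock}(i) and the definition of $u_i$ give
\begin{equation}
\sum_{j\in D}(a_j-p_j^t)\geq u_i^t-\delta,\qquad \sum_{j\in D}(a_j-p_j^{t'})^+\leq u_i^{t'}\quad\text{for all }t'\geq t. \label{eq:clause}
\end{equation}
Subtracting the first inequality from the second at $t'=t$ gives $\hat a(D)-a(D)\leq\delta$. So the conditional expected value of $i$ is at least
\begin{equation}
\sum_{j\in D}r_j(t)a_j\geq\sum_{j\in D}r_j(t)\hat a_j-\delta. \label{eq:value}
\end{equation}
For $t'\geq t$, we have $(a_j-p_j^{t'})^+=(\hat a_j-p_j^{t'})^+$. Hence (\ref{eq:clause}) also gives
\begin{equation}
u_i^t-u_i^{t'}\leq\delta+\sum_{j\in D}\big(\min\{\hat a_j,p_j^{t'}\}-p_j^t\big). \label{eq:drop}
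\end{equation}

Step 2: one claim. We show that, for each $j\in D$,
\begin{equation}
r_j(t)\hat a_j-\E_\xi\big[\min\{\hat a_j,p_j^{t/\xi}\}-p_j^t\big]\geq G_j(t), \label{eq:claim}
\end{equation}
where
\[
G_j(t)=r_j(t)p_j^t-\sum_{\tau\geq t}\Delta_{j\tau}\,(1-r_j(\tau))\,\frac t\tau.
\]
For $y\geq p_j^t$, let $\tau(y)\in[t,1]$ be the last date at which the price of $j$ is at most $y$. Then $\Pr(p_j^{t/\xi}>y)=t/\tau(y)$. So the left-hand side of (\ref{eq:claim}) equals
\[
r_j(t)p_j^t+\int_{p_j^t}^{\hat a_j}\Big(r_j(t)-\frac{t}{\tau(y)}\Big)dy.
\]
By (\ref{eq:window}), $r_j(t)\geq r_j(\tau(y))\,t/\tau(y)$. Thus the integrand is at least $-(1-r_j(\tau(y)))\,t/\tau(y)$. This quantity is nonpositive, and it is zero when $\tau(y)=1$. Every other value of $\tau(y)$ is a grid point $\tau\geq t$, and is taken on a set of length $\Delta_{j\tau}$. This proves (\ref{eq:claim}).

Step 3: one item. By (\ref{eq:jumps}), and since $\int_\tau^1\ell_j(t)r_j(t)\,dt=1-r_j(\tau)$,
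\[
\int_0^1\ell_j(t)G_j(t)\,dt=\sum_\tau\Delta_{j\tau}(1-r_j(\tau))\Big(1-\frac1\tau\int_0^\tau t\,\ell_j(t)\,dt\Big)\geq 0,
\]
where the inequality follows from $t\,\ell_j(t)\leq 1$.

Step 4: conclusion. By (\ref{eq:value}), (\ref{eq:claim}), and (\ref{eq:drop}) with $t'=t/\xi$, the conditional expected value of $i$ is at least
\[
u_i^t-\E_\xi u_i^{t/\xi}-2\delta+\sum_{j\in D}G_j(t).
\]
Take expectations and sum over $i$. By Step 3, the terms $G_j$ make a nonnegative contribution. For each $\xi$, we have $\int_0^1U^{t/\xi}\,dt=\xi\int_0^1U^t\,dt$, and $\E\,\xi=1/2$. Therefore the expected welfare is at least
\[
\frac12\int_0^1U^t\,dt-2n\delta\geq\Big(\frac12-5\gamma\Big)\Phi.\qquad\blacksquare
\]

\bigskip

\textbf{Proof of Theorem \ref{thm:det}.} Let $k_0=-\lceil\log_2n\rceil\leq -1$, and let $k_1$ be the integer with $m<2^{k_1}\leq 2m$. Set
\[
H=k_1-k_0,\qquad\gamma=10^{-4},\qquad\theta=\frac{\gamma}{2mnH}.
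\]
Stage $k_0$ is one round at prices $q^{k_0}=0$, and the sample of each bidder consists of his bid. At each stage $k=k_0+1,\ldots,k_1$, the auctioneer clears supply $2^{-k}$. Let $q^k$ be the resulting prices and $b_i^k$ the numbers of Proposition \ref{prop:clear}(c). With $\delta=\theta(1+|q^{k_1}|)$, at every stage $k\geq k_0$ each sampled bundle of $i$ gives him utility at least $u_i(q^k)-\delta$ at prices $q^k$, and the average demand for each item is at most $2^{-k}$.

Below, sums over stages range over $k_0+1,\ldots,k_1$ unless stated otherwise. Define
\[
\pi^k=q^k-q^{k-1},\qquad\mu_k=\min\{1,2^{-k}\},\qquad W=\sum_k\mu_k|\pi^k|.
\]
Since $|q^{k_1}|\leq 2mW$, we have $nH\delta\leq\gamma(1+W)$.

Step 1: an upper bound on $\OPT$. At stage $k_1$, the average size of a bundle in any sample is at most $m2^{-k_1}<1$. So every sample contains the empty bundle, and $U(q^{k_1})\leq n\delta$. Evaluating the samples of stage $k-1$ at prices $q^k$ gives
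\[
U(q^{k-1})-U(q^k)\leq n\delta+2^{1-k}|\pi^k|.
\]
Sum over $k=1,\ldots,k_1$ and use (\ref{eq:dual}) at $q^0$. Since $k_1+1\leq H$,
\[
\OPT\leq|q^0|+U(q^0)\leq 2W+nH\delta\leq 2W+\gamma(1+W).
\]
As $\OPT\geq 1$, this implies $W\geq 1/3$. Hence
\begin{equation}
nH\delta\leq 4\gamma W,\qquad H\theta\leq\gamma W,\qquad\OPT\leq(2+4\gamma)W. \label{eq:W}
\end{equation}

Step 2: an observable lower bound on welfare. A \emph{selection} specifies, for each bidder $i$ and stage $k>k_0$, an indicator $I_i^k\in\{0,1\}$ and a bundle $C_i^k$. If $I_i^k=1$, then $C_i^k$ belongs to the sample of $i$ at stage $k-1$; otherwise $C_i^k=\emptyset$. Given a selection, assign each item $j\in\bigcup_{i,k}C_i^k$ to a pair $(i,k)$ with $j\in C_i^k$, choosing the largest $k$ and then the smallest $i$. Let $T_i^k\subseteq C_i^k$ be the set of items assigned to $(i,k)$. Bidder $i$ receives $\bigcup_kT_i^k$. We claim that the welfare is at least $Z-nH\delta$, where
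\[
Z=\sum_{i,k}I_i^kb_i^k-\sum_k\sum_{i<i'}\pi^k(C_i^k\cap C_{i'}^k)-\sum_i\sum_{k<l}I_i^k\,q^k(C_i^l).
\]

Fix $(i,k)$ with $I_i^k=1$. Write $C=C_i^k$, $T=T_i^k$ and $X=\bigcup_{l>k}T_i^l$. Then
\begin{align*}
v_i(T\cup X)-v_i(X)&\geq v_i(C\cup X)-v_i((C\setminus T)\cup X)\\
&\geq v_i(C)-u_i(q^k)-q^k(C\setminus T)-q^k(X)\\
&\geq b_i^k-\delta-\pi^k(C)+q^k(T)-\sum_{l>k}q^k(C_i^l).
\end{align*}
The first line uses submodularity. The second uses monotonicity and (\ref{eq:dual}). The third uses $v_i(C)\geq u_i(q^{k-1})-\delta+q^{k-1}(C)$ and $b_i^k\leq u_i(q^{k-1})-u_i(q^k)$.

Sum over all such pairs. The left-hand sides telescope to the welfare. Let $\nu_{jk}$ be the number of bidders $i$ with $j\in C_i^k$. An item $j$ that is assigned at stage $l$ has $\nu_{jk}=0$ for all $k>l$, and $q_j^l=\sum_{k\leq l}\pi_j^k$. Therefore
\[
\sum_{i,k}\big(q^k(T_i^k)-\pi^k(C_i^k)\big)\geq\sum_{j,k}\pi_j^k\big(\min\{1,\nu_{jk}\}-\nu_{jk}\big)\geq-\sum_{j,k}\pi_j^k\binom{\nu_{jk}}{2}.
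\]
The last expression is the second term of $Z$, so the claim follows.

Step 3: a good selection. Let $\alpha=1/24$ and $y_k=\alpha\min\{1,2^k\}$, so that $y_k2^{-k}=\alpha\mu_k$. Independently for each pair $(i,k)$, set $I_i^k=1$ with probability $y_k$, and in this case draw $C_i^k$ uniformly from the sample. Then $\E\,\nu_{jk}\leq y_k2^{1-k}=2\alpha\mu_k$. We bound the expectations of the three sums in $Z$.

By Proposition \ref{prop:clear}(c), the first is at least $\alpha(1-4\gamma)W-H\theta$. By independence, the second is at most $\sum_k\frac12(2\alpha\mu_k)^2|\pi^k|\leq 2\alpha^2W$. Again by independence, the third is at most
\[
\sum_ky_k|q^k|\sum_{l>k}2\alpha\mu_l=2\alpha^2\sum_h|\pi^h|\sum_{k\geq h}\beta_k,\qquad\text{where }\beta_k=\min\{1,2^k\}\sum_{l>k}\mu_l.
\]
For $k\geq 0$, we have $\beta_k\leq 2^{-k}$. For $k<0$, we have $\beta_k\leq(|k|+1)2^{-|k|}$, and these bounds add up to at most $3$. So $\sum_{k\geq h}\beta_k\leq 5\mu_h$ for every $h$, and the third expectation is at most $10\alpha^2W$. With (\ref{eq:W}),
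\[
\E Z-nH\delta\geq\big(\alpha(1-4\gamma)-12\alpha^2-5\gamma\big)W\geq\Big(\frac1{48}-6\gamma\Big)W.
\]

The auctioneer can compute $Z$ for every selection, because it involves only prices, bids, and the numbers $b_i^k$. So she can choose deterministically a selection with $Z\geq\E Z$, for instance by the method of conditional expectations. By Step 2 and (\ref{eq:W}), the ratio is at most $(2+4\gamma)/(1/48-6\gamma)<100$. There are $H$ clearing stages, each with supply at least $1/(2m)$, so the auction is polynomial. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{thm:lb}.} Let $M=\{1,2,3,4\}$. For $x,y\in\{0,1,2\}$, consider the valuations
\[
\begin{array}{c|ccccc}
 & \text{singletons} & \{1,2\} & \{3,4\} & \text{other pairs} & \text{three or four items}\\ \hline
v_1 & 5 & 5+x & 5+y & 10 & 10\\
v_2 & 10 & 20 & 20 & 15 & 20
\end{array}
\]
Both are monotone. For submodularity, it suffices to check that
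\[
v(S\cup\{j\})+v(S\cup\{j'\})\geq v(S)+v(S\cup\{j,j'\})
\]
for distinct $j,j'\notin S$. This is immediate when $|S|$ is $0$ or $2$. When $|S|=1$, at most one of the two pairs on the left is $\{1,2\}$ or $\{3,4\}$. So the left-hand side is at least $15$ for $v_1$ and at least $30$ for $v_2$, as required.

The welfare is at most $25+x$ if bidder 1 receives $\{1,2\}$, at most $25+y$ if he receives $\{3,4\}$, and at most $25$ otherwise. The first two bounds are attainable, so $\OPT=25+\max\{x,y\}$.

Suppose that bidder 1 demands $\{1,2\}$ at prices $p$. Comparison with $\{2\}$ gives $p_1\leq x\leq 2$, and comparison with $\{1,3\}$ gives $p_3\geq 5-x\geq 3$. So $p$ belongs to
\[
A=\{p:p_1\leq 2,\ p_3\geq 3\}.
\]
Outside $A$, he never demands $\{1,2\}$, and his demand correspondence does not depend on $x$. Symmetrically, it does not depend on $y$ outside
\[
A'=\{p:p_3\leq 2,\ p_1\geq 3\}.
\]
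No ascending path meets both $A$ and $A'$.

Fix the random choices of the auctioneer. Until the prices of bidder 1 enter $A\cup A'$, the auction runs in the same way for all $(x,y)$. If they enter $A$, they never enter $A'$, and the outcome does not depend on $y$. Otherwise, the outcome does not depend on $x$.

Now draw $(x,y)$ uniformly from $\{(1,0),(1,2),(0,1),(2,1)\}$. The expected optimum is $25+6/4=106/4$. By symmetry, assume that the outcome does not depend on $y$. Then it is the same at $(1,0)$ and $(1,2)$, and the welfare in excess of $25$ adds up to at most $2$ over these two profiles. Over the other two, it adds up to at most $3$. So the expected welfare is at most $25+5/4=105/4$. This remains true after averaging over the auctioneer's random choices. Hence, at one of the four profiles, the expected welfare is at most $\frac{105}{106}\OPT$. $\blacksquare$

\bigskip

\end{document}
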